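\documentclass{amsart}
\usepackage{amssymb}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cT{{\mathcal T}}
\def\Hdel{H_{\mathcal D}}
\def\Ubar{{\overline U}}
\def\Xbar{{\overline X}}
\def\sd{_\bullet}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\tr{\operatorname{Tr}}
\newcommand\diag{\operatorname{diag}}

\numberwithin{equation}{subsection}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\begin{document}

\title{Regulators of Flat Bundles over Simplicial Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an algebraic flat bundle over a smooth simplicial variety, we show that
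the Cheeger-Simons class $\widehat c_p$ maps to the Beilinson class $c_p^B$
for every $p\ge2$. The equality is integral, the connection may have
irregular singularities, and any reductive structure group is allowed.
Singular varieties and quotient stacks are covered as special cases. We also
prove the simplicial comparison for $F^1$-connections that Dupont, Hain and
Zucker formulated and left open, and with it their conjecture on
$BGL_n(\C)^\delta$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a complex reductive group and let $u\in H^{2p}(BG,\Z(p))$, with
$p\ge1$. The main example is the Chern class $u=c_p$ of $GL_n(\C)$. An
algebraic principal $G$-bundle $P$ over a smooth simplicial variety $X\sd$
has a characteristic class in Deligne-Beilinson cohomology \cite{Be},
$$
u^B(P)\in\Hdel^{2p}(X\sd,\Z(p)).
$$
A flat connection $\nabla$ on $P$ provides a second class, that of Cheeger
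and Simons \cite{CS},
$$
\widehat u(P,\nabla)\in H^{2p-1}(X\sd,\C/\Z(p)).
$$
The first depends only on the algebraic bundle, and the second only on the
monodromy. They can be compared by means of the canonical map
\begin{equation}\label{nat}
H^{2p-1}(X\sd,\C/\Z(p))\to\Hdel^{2p}(X\sd,\Z(p)).\tag{1}
\end{equation}
Dupont, Hain and Zucker \cite[Theorem~1]{DHZ} proved that $\widehat c_p$
maps to $c_p^B$ when the base is a single smooth variety and $\nabla$ has
regular singularities. We remove both hypotheses.

\begin{bigtheorem}\label{thm1}
Let $P$ be an algebraic principal $G$-bundle with an integrable algebraic
connection $\nabla$ over a smooth simplicial variety $X\sd$. If $p\ge2$, then
\textup{(\ref{nat})} takes $\widehat u(P,\nabla)$ to $u^B(P)$, whatever the
singularities of $\nabla$ at infinity. If they are regular, the same is true
for $p=1$.
\end{bigtheorem}

\noindent For irregular connections the assertion fails when $p=1$, and we
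compute the discrepancy. Flatness cannot be weakened to the vanishing of the
Chern forms. These points, and the application to singular varieties and
quotient stacks, are treated in Section~\ref{compl}.

Over a smooth projective base the comparison goes back to Bloch \cite{Bl},
for unitary monodromy, and to Soul\'e \cite{So}. Brylinski \cite{Br} gave
another proof in the regular quasi-projective case, and Esnault \cite{Es}
constructed liftings of $c_p^B$ by a splitting principle. On a smooth
projective variety the classes are torsion for $p\ge2$, by Reznikov
\cite{Re}. Iyer and Simpson \cite{IS1,IS2} prove torsion for canonical
extensions of regular connections with unipotent local monodromy. Over a
simplicial base the classes can have infinite order, for they include the
regulators on $K_{2p-1}(\C)$.

Our second result concerns connections that need not be flat. Suppose that
$X\sd=\Xbar\sd-D\sd$, where $\Xbar\sd$ has smooth complete components and
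$D\sd$ is a normal crossings divisor, and that $P$ extends to an algebraic
$G$-bundle on $\Xbar\sd$. An {\it $F^1$-connection} is a connection whose
matrices on $\Delta^n\times X_n$, in local holomorphic frames of the
extension, are combinations of sections of $\Omega^1_{\Xbar_n}(\log D_n)$
with coefficients smooth on $\Delta^n\times\Xbar_n$. Its Cheeger-Simons
differential character has a natural image in Deligne-Beilinson cohomology
(see \ref{cs}).

\begin{bigtheorem}\label{thm2}
If $\nabla$ is an $F^1$-connection on $P\to X\sd$, then the image of
$\widehat u(P,\nabla)$ in $\Hdel^{2p}(X\sd,\Z(p))$ is $u^B(P)$, for every
$p\ge1$.
\end{bigtheorem}

\noindent For Chern classes this is Statement~6.1.1 of \cite{DHZ}, proved
there for a single variety. Taking for $X\sd$ the classifying space of the
discrete group $GL_n(\C)^\delta$, we obtain their Conjecture~4.

\begin{bigtheorem}\label{thm3}
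The universal classes $c_p^B$ and $\widehat c_p$ are equal in
$H^{2p-1}(BGL_n(\C)^\delta,\C/\Z(p))$, for $p\ge1$ and $1\le n\le\infty$.
\end{bigtheorem}

This is the easiest case, and the one nearest to earlier work; compare
\cite{Es,Ka,Ta}. Together with \cite[Theorem~3]{DHZ} it shows that Borel's
regulator is twice Beilinson's. That consequence is a theorem of Burgos Gil
\cite{Bu}, of which Tamme \cite{Ta} gave a second proof.

The obstacle met in \cite{DHZ} is that the Maurer-Cartan form of $GL_n(\C)$
is not logarithmic. We avoid it by passing to line bundles before classifying
anything. The difference of the two classes comes from an invariant, the
{\it defect}, which is linear in the invariant polynomial. We show on the
flag bundle that the defect vanishes for all {\it tempered} connections,
those of logarithmic growth relative to a parabolic structure with real
weights. This gives Theorem~\ref{thm2}.

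An irregular flat connection is not tempered. If it is semisimple, however,
Mochizuki's theory \cite{Mo} provides a pluriharmonic metric, and the Chern
connection of that metric is tempered. For $p\ge2$ the transgression form
between the two connections is zero because the Higgs field satisfies
$\theta\wedge\theta=0$. This is the identity on which Reznikov's argument
rests. Over a simplicial base one cannot reduce to the semisimple case, since
composition series on the various $X_n$ need not be compatible with the face
maps. We therefore construct on each $X_n$ a tempered connection that
respects {\it all} flat subbundles at once, and interpolate over the
simplices so that some filtration with semisimple quotients is preserved near
each point. The use of connections that preserve filtrations only locally is
an idea of Deligne, developed in \cite{IS1}.

Section~\ref{growth} describes Deligne-Beilinson cohomology by forms of
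logarithmic growth, and Section~\ref{defect} introduces the defect.
Theorems~\ref{thm2} and~\ref{thm3} are proved in Section~\ref{pf2}, and
Theorem~\ref{thm1} in Section~\ref{pf1}. Two analytic arguments are deferred
to the appendix.

\subsection{Conventions}
Varieties are separated and defined over $\C$, and $\Z(p)=(2\pi i)^p\Z$. As
in \cite[Appendix~C]{DHZ}, simplicial objects need only have face maps, and
each $X_n$ is a possibly infinite disjoint union of smooth varieties. A
variety is viewed as a constant simplicial variety. A bundle, or a flat
bundle, on $X\sd$ consists of such objects on the $X_n$, compatible under
pullback by the face maps. Flat bundles, their subbundles and their morphisms
are algebraic.

If $K$ is a contravariant functor from connected smooth varieties to
complexes, $K(X\sd)$ denotes the total complex of
$n\mapsto\prod_UK(U)$, where $U$ runs over the components of $X_n$. This
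applies to the smooth complex forms $A(U)$ and to the smooth singular
cochains $S(U,\C/\Z(p))$. Integration of forms is written
$\iota:A\to S(-,\C/\Z(p))$.

We write $A|X\sd|$ for the complex of compatible families of forms on the
$\Delta^n\times X_n$. Integration over the simplices is a quasi-isomorphism
$\int:A|X\sd|\to A(X\sd)$ \cite{Du}. A connection on $P$ is a compatible
family of smooth connections over the $\Delta^n\times X_n$. For a linear
algebraic group $G$, let $I^p(G)$ be the space of invariant polynomials of
degree $p$ on its Lie algebra. For $\Phi\in I^p(G)$ we have the Chern-Weil
form $\Phi(\nabla)\in A^{2p}|X\sd|$ and the transgression form
$$
\Phi(\nabla_0,\nabla_1)
=p\int_0^1\Phi(\nabla_1-\nabla_0,\Theta_s,\dots,\Theta_s)\,ds,
$$
where $\Theta_s$ is the curvature of $(1-s)\nabla_0+s\nabla_1$. Its
differential is $\Phi(\nabla_1)-\Phi(\nabla_0)$. Moreover
$\Phi(\nabla_0,\nabla_1)+\Phi(\nabla_1,\nabla_2)-\Phi(\nabla_0,\nabla_2)$ is
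exact. On a general linear group we put $N_p(x)=\tr(x^p)$.

\section{Forms of Logarithmic Growth}\label{growth}

\subsection{Tempered forms}
Let $U$ be a connected smooth variety of dimension $d$. A {\it
compactification} of $U$ will be a smooth complete variety $\Ubar$ in which
$D=\Ubar-U$ is a simple normal crossings divisor. Any two are dominated by a
third. A morphism $U'\to U$ extends to a morphism from some compactification
of $U'$ to any given $\Ubar$. A {\it chart} on $\Ubar$ has coordinates in
which $D=\{z_1\cdots z_k=0\}$, with $k\ge0$. We put
$$
w_j=\log z_j\quad(j\le k),\qquad w_j=z_j\quad(j>k),\qquad
|z|^a=\prod_{j\le k}|z_j|^{a_j}\quad(a\in\R^k).
$$
Forms are measured with a hermitian metric on $\Omega^1_\Ubar(\log D)$, so
the $dw_j$ have length comparable to $1$. For non-negative functions we write
$f\prec g$ if, locally on $\Ubar$, there are $C$ and $N$ such that
$$
f\le C\Big(1+\sum_{j\le k}\big|\log|z_j|\big|\Big)^Ng.
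$$
We write $f\asymp g$ if $f\prec g$ and $g\prec f$.

\begin{definition}
A smooth form $\alpha$ on $U$ is {\it tempered} if $|\alpha|\prec1$ and
$|d\alpha|\prec1$ on some compactification. The tempered forms make up a
differential graded algebra $T(U)$. We set
$$
F^pT(U)=T(U)\cap F^pA(U),\qquad Q_p(U)=A(U)/F^pT(U),
$$
where $F^pA$ is the sum of the forms of type $(r,s)$ with $r\ge p$.
\end{definition}

Under a morphism of compactifications, each $z_j$ with $j\le k$ pulls back to
a unit times a monomial in the boundary coordinates. Hence $F^pT$ and $Q_p$
are contravariant functors.

\begin{proposition}\label{poincare}
The inclusion $F^pA(\Ubar\log D)\to F^pT(U)$ of the smooth logarithmic
complex is a quasi-isomorphism.
\end{proposition}

In \ref{A1} we deduce this from the Poincar\'e lemma of Burgos Gil, Kramer
and K\"uhn \cite{BKK}. By Hodge theory \cite{De}, it gives
\begin{equation}\label{hodge}
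H^k(F^pT(U))=F^pH^k(U,\C),\qquad H^k(Q_p(U))=H^k(U,\C)/F^p.
\end{equation}

\subsection{Deligne-Beilinson cohomology}
By \ref{poincare}, $\Hdel^\bullet(X\sd,\Z(p))$ is the cohomology of the
shifted cone of $\iota:F^pT(X\sd)\to S(X\sd,\C/\Z(p))$. We represent a class
of degree $2p$ by a pair
$$
(\beta,y)\in F^pT^{2p}(X\sd)\oplus S^{2p-1}(X\sd,\C/\Z(p)),
\qquad d\beta=0,\quad\delta y=\iota\beta,
$$
taken modulo the pairs $(d\eta,\iota\eta+\delta x)$ with
$\eta\in F^pT^{2p-1}(X\sd)$. Signs are fixed so that (\ref{nat}) is
$y\mapsto(0,y)$. There is an exact sequence
\begin{equation}\label{les}
H^{2p-1}(Q_p(X\sd))\xrightarrow{\ \kappa\ }\Hdel^{2p}(X\sd,\Z(p))\to
H^{2p}(X\sd,\Z(p))\to H^{2p}(Q_p(X\sd)),
\end{equation}
in which $\kappa(\gamma)=(d\gamma,\iota\gamma)$.

\begin{lemma}\label{pull}
Let $f:Y\sd\to X\sd$ be a morphism of smooth simplicial varieties.
\begin{enumerate}
\item[(i)] If each $Y_n\to X_n$ is a topological fiber bundle with
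$(2p+2)$-connected fibers, then $f^*$ is bijective on $H^k(Q_p)$ and on
$\Hdel^k(-,\Z(p))$ for $k\le2p$.
\item[(ii)] If $Y\sd$ is the bundle of complete flags of a vector bundle on
$X\sd$, then $f^*$ is injective on $H^\bullet(Q_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On each component, $f^*$ is bijective on singular cohomology in degrees
$\le2p+2$, and it is strict for $F$. Apply (\ref{hodge}), the spectral
sequence of the filtration by simplicial degree, and the five lemma.

(ii) It suffices to treat the projective bundle $\PP(E)$ of a bundle of rank
$r$. Let $\xi\in F^1T^2(\PP(E))$ be the first entry of a pair representing
$c_1^B(\mathcal O(1))$. The Alexander-Whitney products
$x\mapsto f^*x\cup\xi^j$ define a chain map
$$
\bigoplus_{0\le j<r}Q_{p-j}(X\sd)[-2j]\to Q_p(\PP(E))
$$
that respects the filtration by simplicial degree. It is bijective on the
$E_1$ terms, by (\ref{hodge}) and the projective bundle formula. So it is a
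quasi-isomorphism, and $f^*$ is its restriction to a direct summand.
\end{proof}

\section{The Defect of a Connection}\label{defect}

\subsection{Classifying spaces}\label{class}
Let $G$ be any linear algebraic group. By \cite[Remark~1.4]{To}, some
representation of $G$ has an invariant open subset $W$, with complement of
codimension at least $p+2$, that is a principal $G$-bundle over a smooth
variety $B$. Then $W$ is $(2p+2)$-connected, and $B$ has the cohomology of
$BG$ in degrees $\le2p+2$. The rational cohomology of $BG$ vanishes in odd
degrees and has type $(j,j)$ in degree $2j$ \cite[III, 9.1.1]{De}. Therefore
\begin{equation}\label{univ}
\begin{gathered}
H^{2p-1}(Q_p(B))=H^{2p}(Q_p(B))=0,\\
\Hdel^{2p}(B,\Z(p))\cong H^{2p}(BG,\Z(p)).
\end{gathered}
\end{equation}
For a $G$-bundle $P\to X\sd$, put $X'\sd=(P\times W)/G$. The two projections
$$
X\sd\xleftarrow{\ q\ }X'\sd\xrightarrow{\ g\ }B
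$$
satisfy $q^*P=g^*W$, and \ref{pull}(i) applies to $q$. The Beilinson class is
natural, so it is characterized by $q^*u^B(P)=g^*u$, where $u$ is lifted to
Deligne-Beilinson cohomology by (\ref{univ}).

\subsection{Cheeger-Simons classes}\label{cs}
A differential character of degree $2p$ on $X\sd$ is a pair $(\alpha,y)$,
where $\alpha\in A^{2p}|X\sd|$ is closed, $y\in S^{2p-1}(X\sd,\C/\Z(p))$ is
taken modulo coboundaries, and $\delta y=\iota\int\alpha$. If
$\int\alpha\in F^pT(X\sd)$, its {\it image} in $\Hdel^{2p}(X\sd,\Z(p))$ is
the class of $(\int\alpha,y)$. For logarithmic $\alpha$ this is the map of
\cite{DHZ}, and for $\alpha=0$ it is (\ref{nat}).

Let $G$ be reductive, and let $\Phi\in I^p(G)$ correspond to the complex
class of $u$. The Cheeger-Simons character $\widehat u(P,\nabla)$ is natural
under pullback, has first entry $\Phi(\nabla)$ and integral class $u(P)$, and
satisfies
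\begin{equation}\label{var}
\widehat u(P,\nabla_1)-\widehat u(P,\nabla_0)
=\big(d\eta,\,\iota{\textstyle\int}\eta\big),
\qquad\eta=\Phi(\nabla_0,\nabla_1).
\end{equation}
See \cite[\S2]{CS} for manifolds and \cite[\S6.1 and Appendix~C]{DHZ} for
Chern classes of simplicial bundles. For general $G$, the simplicial classes
are obtained from the class on the manifold $B$ by the argument of
\ref{exist} below, with $\C/\Z(p)$-cochains in place of $Q_p$.

\subsection{Existence and uniqueness of the defect}
The following secondary invariant is in the spirit of Karoubi's classes
\cite{Ka}; see also \cite{Ta}.

\begin{proposition}\label{exist}
Let $G$ be a linear algebraic group and $\Phi\in I^p(G)$. There is a unique
rule assigning to each algebraic $G$-bundle $P\to X\sd$ with a smooth
connection $\nabla$ an element
$$
\gamma_\Phi(\nabla)\in Q_p^{2p-1}(X\sd)/dQ_p^{2p-2}(X\sd),
$$
its {\it defect}, such that:
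\begin{enumerate}
\item[(a)] $\gamma_\Phi$ is natural under algebraic bundle maps;
\item[(b)] $d\gamma_\Phi(\nabla)=\int\Phi(\nabla)$ in $Q_p(X\sd)$;
\item[(c)] $\gamma_\Phi(\nabla_1)-\gamma_\Phi(\nabla_0)
=\int\Phi(\nabla_0,\nabla_1)$.
\end{enumerate}
The defect is linear in $\Phi$. For a homomorphism $\rho:G\to G'$ and
$\Phi'\in I^p(G')$, one has
$\gamma_{\rho^*\Phi'}(\nabla)=\gamma_{\Phi'}(\rho_*\nabla)$.
\end{proposition}

\begin{proof}
Choose a connection $\nabla^W$ on $W\to B$. By (\ref{univ}), the equation
$d\gamma^W=\int\Phi(\nabla^W)$ has a solution in $Q_p(B)$, unique modulo
exact elements. Conditions (a)--(c) force
$$
q^*\gamma_\Phi(\nabla)=g^*\gamma^W+{\textstyle\int}\Phi(g^*\nabla^W,q^*\nabla).
$$
The right side has differential $q^*\int\Phi(\nabla)$. Since $q^*$ is
injective on $H^{2p}(Q_p)$, equation (b) can be solved. Since $q^*$ is
bijective on $H^{2p-1}(Q_p)$, exactly one solution modulo exact elements has
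the prescribed pullback. The resulting rule is natural, and it satisfies (c)
because transgression forms are additive modulo exact forms. The last two
assertions follow from uniqueness.
\end{proof}

When $\int\Phi(\nabla)\in F^pT(X\sd)$, the defect lies in
$H^{2p-1}(Q_p(X\sd))$. It then measures the failure of the comparison,
torsion included.

\begin{proposition}\label{measure}
Let $G$, $u$ and $\Phi$ be as in \ref{cs}, and suppose that
$\int\Phi(\nabla)\in F^pT(X\sd)$. Then the image of $\widehat u(P,\nabla)$ in
$\Hdel^{2p}(X\sd,\Z(p))$ is $u^B(P)+\kappa(\gamma_\Phi(\nabla))$.
\end{proposition}

\begin{proof}
For an arbitrary connection, write $\widehat u(P,\nabla)=(\Phi(\nabla),y)$
and lift the defect to $\gamma\in A^{2p-1}(X\sd)$. By (b), the pair
$$
\big({\textstyle\int}\Phi(\nabla)-d\gamma,\ y-\iota\gamma\big)
$$
defines a Deligne-Beilinson class, which does not depend on the lift. By
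(\ref{var}) and (c), it does not depend on $\nabla$ either. It is natural,
and its integral class is $u(P)$. By \ref{class} it equals $u^B(P)$.
\end{proof}

The next classical fact reduces everything to vector bundles and the
polynomial $N_p$.

\begin{lemma}\label{traces}
If $G$ is reductive, $I^p(G)$ is spanned by the $\rho^*N_p$, as $\rho$ runs
over the algebraic representations of $G$.
\end{lemma}

\begin{proof}
Let $G$ be connected. Then $I^p(G)$ embeds in the Weyl invariants on the Lie
algebra of a maximal torus. These are spanned by the orbit sums of
$\lambda^p$, for dominant characters $\lambda$. By induction on the highest
weight, each orbit sum is a combination of the $\rho^*N_p$. If $G$ is not
connected, average over $G/G^0$; the sum of the conjugates of $\rho^*N_p$ is
the polynomial attached to the induced representation.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{pf2}

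\subsection{Monomial metrics}\label{mono}
Let $E$ be an algebraic vector bundle over a connected smooth variety $U$,
with a hermitian metric $h$. Meromorphy along $D$ always refers to the
algebraic structure of $E$.

\begin{definition}
A {\it weighted frame} on a chart of $\Ubar$ consists of meromorphic sections
$v_1,\dots,v_r$, forming a frame off $D$, and of weights
$a_1,\dots,a_r\in\R^k$, such that
$$
\Big|\sum c_iv_i\Big|_h\asymp\sum|c_i|\,|z|^{a_i}
\qquad\text{uniformly in }c\in\C^r.
$$
The metric is {\it monomial} if some compactification is covered by charts
with weighted frames.
\end{definition}

Pullbacks, duals, tensor products and exterior powers of monomial metrics are
monomial. Given a real number for each component of $D$, forming a vector
$a$, let $E^a$ be the sheaf on $\Ubar$ of holomorphic sections $s$ of $E$
with $|s|_h\prec|z|^a$. Laurent expansion shows that $E^a$ is locally free,
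with basis $z^{\lceil a-a_i\rceil}v_i$. By GAGA it is an algebraic extension
of $E$.

The $E^a$ form a filtered bundle in the sense of \cite{Si,Mo}. Conversely, a
partition of unity shows that every filtered bundle comes from a monomial
metric. A holomorphic map $\phi:E\to E'$ satisfies $|\phi|\prec1$ if and only
if $\phi(E^a)\subset E'^a$ for all $a$.

\subsection{Tempered connections}
For a frame $v$, let $d_v$ be the connection that annihilates the $v_i$.

\begin{definition}\label{temp}
Let $h$ be monomial. A connection $\nabla$ on $E$ over $\Delta^n\times U$,
with curvature $\Theta$, is {\it tempered} relative to $h$ if the following
holds on some compactification covered by weighted frames $v$. The
$\End(E)$-valued form $\omega=\nabla-d_v$ involves only the $dw_j$, and
$$
|\omega|_h\prec1,\qquad|\Theta|_h\prec1,\qquad
\text{uniformly on }\Delta^n.
$$
A connection on a vector bundle over $X\sd$ is tempered if this holds on
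every component of every $X_n$, relative to monomial metrics that are
compatible with the face maps up to $\asymp$.
\end{definition}

The choice of weighted frame is immaterial. Indeed, the explicit basis of
$E^a$ shows that $d_vE^a\subset E^a\otimes\Omega^1(\log D)$, whence
$|d_v-d_{v'}|_h\prec1$ for any other weighted frame $v'$. Temperedness is
preserved by pullback, in particular by passage to a dominating
compactification, and by tensor operations. For a line bundle over
$\Delta^n\times U$ it does not depend on $h$. In that case it says that the
connection form in a meromorphic frame has type $(1,0)$ along $U$, and that
this form and its differential are $\prec1$.

\begin{lemma}\label{convex}
\textup{(i)} Let $\nabla_i$ be finitely many connections that are tempered
relative to $h$ on $\Ubar$, and let $\rho_i$ be smooth functions on
$\Delta^n\times\Ubar$ with sum $1$. Then $\sum\rho_i\nabla_i$ is tempered.
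Here $\nabla_i$ need only be defined near the support of $\rho_i$.

\textup{(ii)} Let $\nabla_0,\nabla_1$ be connections on a vector bundle over
$X\sd$ that, on each $\Delta^n\times U$, are tempered relative to the same
metric. Then $\int N_p(\nabla_i)$ and $\int N_p(\nabla_0,\nabla_1)$ lie in
$F^pT(X\sd)$. In particular,
$\gamma_{N_p}(\nabla_0)=\gamma_{N_p}(\nabla_1)$.
\end{lemma}

\begin{proof}
Since $\Theta=d_v\omega+\omega\wedge\omega$, the estimates in \ref{temp} are
equivalent to the linear conditions $|\omega|_h\prec1$ and
$|d_v\omega|_h\prec1$. This gives (i).

In (ii), every term of $\nabla_1-\nabla_0$ and of $\Theta_s$ contains some
$dw_j$, and both are $\prec1$ uniformly. So on $\Delta^n\times U$ the forms
$N_p(\nabla_i)$ and $N_p(\nabla_0,\nabla_1)$ lie in $F^p$, and they and their
differentials are $\prec1$. By Stokes' formula the same holds after
integration over $\Delta^n$.
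\end{proof}

\subsection{Flags}
The metric induced on a subbundle need not be monomial when the weights are
irrational. The following estimate is sufficient for our purpose.

\begin{lemma}\label{line}
Let $h$ be a monomial metric on $E$, and let $L\subset E$ be an algebraic
line subbundle. On some compactification, and hence on all that dominate it,
$L$ has local meromorphic frames $x$, and $|d_vx|_h\prec|x|_h$ for every such
$x$ and every weighted frame $v$.
\end{lemma}

\begin{proof}
Cover $\Ubar$ by finitely many charts with weighted frames, and extend each
of their weights by zero to all components of $D$. For each of these finitely
many vectors $a$, let $\Lambda_a$ be the dual of the bundle $(E^\vee)^{-a}$.
Then $L$ defines a section of $\PP(\Lambda_a)$ over $U$. Choose a
compactification $\Ubar'\to\Ubar$ on which all these sections extend to
morphisms.

We work near a point of $\Ubar'$, lying over one of the chosen charts. For
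each $i$, the bundle $L$ has a frame $x^{(i)}$ that is a nowhere vanishing
holomorphic section of the pullback of $\Lambda_{a_i}$. Write
$$
x=\sum c_iv_i,\qquad x=m_ix^{(i)}.
$$
The function $m_i$ is a unit times a Laurent monomial in the boundary
coordinates. The dual vector $v_i^*$ belongs to $(E^\vee)^{-a_i}$, so
$c_i/m_i$ is holomorphic, and thus $|dc_i|\prec|m_i|$. Also, some local
section $\phi$ of $(E^\vee)^{-a_i}$ has $\phi(x^{(i)})$ invertible. Hence
$$
|m_i|\prec|\phi(x)|\prec|z|^{-a_i}|x|_h.
$$
Together these give $|dc_i|\,|z|^{a_i}\prec|x|_h$. This is the estimate for
the chosen frame $v$, and therefore for all weighted frames.
\end{proof}

\begin{proposition}\label{flag}
Let $h$ be a monomial metric on $E$, and let
$0=S_0\subset\dots\subset S_r=E$ be a complete flag of algebraic subbundles.
\begin{enumerate}
\item[(i)] Some tempered connection on $E\to U$ preserves the flag.
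\item[(ii)] A tempered connection over $\Delta^n\times U$ that preserves the
flag induces tempered connections on the line bundles $S_i/S_{i-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a compactification on which \ref{line} holds for each
$\det S_i\subset\wedge^iE$, and let $x_i$ be a local meromorphic frame of
$\det S_i$.

(i) By \ref{convex}(i) it suffices to work on a chart. Let $h_0\asymp h$ be
the metric for which the $v_i$ are orthogonal of length $|z|^{a_i}$. Its
Chern connection
$$
\nabla_0=d_v+\diag\Big(\sum_ja_{ij}\,dw_j\Big)
$$
is flat and tempered. Let $\Pi_i$ be the $h_0$-orthogonal projection onto
$S_i$. The Pl\"ucker embedding is an isometric immersion, so
$$
|\nabla_0\Pi_i|_{h_0}\le C\,|\nabla_0x_i|_{h_0}/|x_i|_{h_0}\prec1.
$$
Put $\pi_i=\Pi_i-\Pi_{i-1}$ and
$\beta=\sum_{i>j}\pi_i(\nabla_0\pi_j)\pi_j$. Then $\nabla_0-\beta$ preserves
the flag. The form $\beta$ has type $(1,0)$ because the flag is holomorphic,
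and $|\beta|\prec1$. Since $\nabla_0$ is flat, $\nabla_0\beta$ involves only
first derivatives of the $\pi_i$. Thus the curvature
$-\nabla_0\beta+\beta\wedge\beta$ is $\prec1$ as well.

(ii) The connection form $\nabla x_i/x_i$ of $\det S_i$ is $\prec1$ by
\ref{line}, and its differential is bounded by a multiple of $|\Theta|_h$.
Now use $S_i/S_{i-1}=\det S_i\otimes(\det S_{i-1})^{-1}$.
\end{proof}

\subsection{Vanishing of the defect}

\begin{theorem}\label{vanish}
If $\nabla$ is a tempered connection on an algebraic vector bundle
$E\to X\sd$, then $\gamma_{N_p}(\nabla)=0$ for all $p\ge1$.
\end{theorem}

\begin{proof}
First let $E$ be a line bundle, and assume only that $\nabla$ is tempered on
each $\Delta^n\times U$. In \ref{class} take $B=\PP^N$, with the Chern
connection $\nabla^W$ of the Fubini-Study metric. This connection is
tempered, and its defect lies in $H^{2p-1}(Q_p(\PP^N))=0$. By
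\ref{convex}(ii),
$$
q^*\gamma_{N_p}(\nabla)=g^*\gamma_{N_p}(\nabla^W)=0,
$$
and $q^*$ is injective on $H^{2p-1}(Q_p)$.

In general, \ref{pull}(ii) allows us to assume that $E$ has a complete flag
over $X\sd$. By \ref{flag}(i), choose a tempered connection $\nabla'_0$ over
$X_0$ that preserves it. If $\nu_0,\dots,\nu_n:X_n\to X_0$ are the vertex
maps, the formula
$$
\nabla'=\sum_{j=0}^nt_j\,\nu_j^*\nabla'_0\qquad\text{on }\Delta^n\times X_n
$$
defines a connection on $E$ that preserves the flag. The metrics are
compatible with the face maps, so $\nabla'$ is tempered relative to the same
metrics as $\nabla$. By \ref{convex}(ii) the two have the same defect.

Now $\nabla'$ comes from a bundle whose structure group consists of the upper
triangular matrices. On the Lie algebra of that group, $N_p$ is the sum of
the $p$th powers of the diagonal entries. By the last assertions of
\ref{exist}, $\gamma_{N_p}(\nabla')$ is the sum of the defects of the
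connections induced on the $S_i/S_{i-1}$. These vanish by \ref{flag}(ii) and
the case of line bundles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\rho$ be a representation of $G$. Give the associated vector bundle on
each $\Xbar_n$ a smooth metric. These metrics are monomial, with all weights
zero, and are compatible with the face maps up to bounded factors on each
component. (If $D_n$ does not have simple normal crossings, pass to a
dominating compactification.) The connection $\rho_*\nabla$ is tempered
relative to them, so $\gamma_{\rho^*N_p}(\nabla)=0$ by \ref{vanish}. By
\ref{traces} every $\gamma_\Phi(\nabla)$ vanishes, and \ref{measure} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The components of $BGL_n(\C)^\delta$ are points. Hence $F^pT=0$, the map
(\ref{nat}) is bijective, and the universal flat connection is an
$F^1$-connection. Theorem~\ref{thm2} gives the result for finite $n$. Since
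$\C/\Z(p)$ is divisible, a class is determined by its values on homology.
Homology commutes with the union over $n$, and the case $n=\infty$ follows.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{pf1}

In \ref{dm}--\ref{ext}, all base varieties are connected, smooth and
quasi-projective.

\subsection{Deligne-Malgrange metrics}\label{dm}
Let $(E,\nabla)$ be a flat vector bundle on $U$. At the center of a chart of
$\Ubar$, put
$$
R_e=\C[[z_1^{1/e},\dots,z_k^{1/e},z_{k+1},\dots,z_d]],\qquad
K_e=R_e[(z_1\cdots z_k)^{-1}].
$$
Call a basis of $E\otimes K_e$ {\it normal} if the connection matrix in it is
$$
\diag(d\mathfrak a_1,\dots,d\mathfrak a_r)+\sum_{j\le k}M_j\,\frac{dz_j}{z_j}.
$$
Here $\mathfrak a_i\in K_e$, the $M_j$ are constant matrices commuting with
each other and with $\diag(\mathfrak a_i)$, and the semisimple part of $M_j$
is a diagonal matrix $\diag(\alpha_{1j},\dots,\alpha_{rj})$. The $i$th basis
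vector is given the weight $(\operatorname{Re}\alpha_{ij})_j\in\R^k$.

Any basis of $E\otimes K_e$ with weights $b_i$ defines a filtration. Its step
of index $a\in\R^k$ consists of the vectors whose $i$th coordinate, for every
$i$, involves only monomials with exponent $\ge a-b_i$ in $z_1,\dots,z_k$.

\begin{definition}
A monomial metric on $E$ is a {\it DM metric} if, at every point of some
compactification, a weighted frame and a normal basis define the same
filtration of $E\otimes K_e$, for some $e$.
\end{definition}

In other words, the $E^a$ form the Deligne-Malgrange filtered bundle. For any
metric $h$ on $E$, write
$$
\nabla=\nabla^u+\theta+\theta^\dagger,
$$
where $\nabla^u$ is unitary, $\theta$ has type $(1,0)$, and $\theta^\dagger$
is its adjoint. The Chern connection of $h$ on the holomorphic bundle $E$ is
$\nabla-2\theta$. The metric is {\it pluriharmonic} if $\nabla^u\theta=0$ and
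$\theta\wedge\theta=0$. This condition is preserved by pullback and by tensor
operations. We use the following deep results.

\begin{theorem}[Kedlaya, Mochizuki]\label{KM}
\textup{(i)} Every flat bundle on $U$ has a DM metric.

\textup{(ii)} Every semisimple flat bundle on $U$ has a pluriharmonic DM
metric $h$. On a suitable compactification covered by weighted frames, the
curvature of its Chern connection is bounded with respect to $h$ and the
Poincar\'e metric.
\end{theorem}

Part (i) is the existence of a good Deligne-Malgrange filtered bundle after
resolution of turning points \cite[\S2.7 and \S16.2]{Mo}; see also \cite{Ke}.
Part (ii) is due to Mochizuki. A good wild pluriharmonic metric adapted to
this filtered bundle is constructed in \cite[Theorem~16.1.1 and \S16.2]{Mo};
see also \cite[\S4.3]{Sa}. The curvature bound is the acceptability of good
wild harmonic bundles \cite[Chapter~7]{Mo}. That the metric is monomial is
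the weak norm estimate \cite[Theorem~21.3.2]{Mo}, also proved in
\cite[Theorem~1.4]{FFO}.

We need the following standard formal properties.

\begin{lemma}\label{formal}
\textup{(i)} Pullbacks and exterior powers of DM metrics are DM metrics.

\textup{(ii)} A morphism $\phi$ of flat bundles satisfies $|\phi|\prec1$ for
DM metrics. In particular, any two DM metrics on $E$ are equivalent under
$\asymp$.

\textup{(iii)} Let $0\to E'\to E\to E''\to0$ be an exact sequence of flat
bundles, with metrics that are DM on $\Ubar$. Then
$0\to E'^a\to E^a\to E''^a\to0$ is exact for all $a$.
\end{lemma}

\begin{proof}
(i) The case of exterior powers is clear. For a morphism $f$ of
compactifications, write $f^*z_j=\varepsilon_j\prod_ly_l^{n_{jl}}$ for
$j\le k$, with units $\varepsilon_j$. After a choice of roots, $f^*$ extends
to $K_e$. The pullback of a normal basis becomes normal after the change of
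basis $\prod\varepsilon_j^{-M_j}$, which preserves the filtration. The new
residues are $\sum_jn_{jl}M_j$. So the weights of a normal basis transform by
the same linear map as those of a weighted frame. Since $n_{jl}\ge0$, the
divisibility conditions on the transition matrix and its inverse, which
express the equality of the two filtrations, are preserved.

(ii), (iii) By (i) we may use a common compactification and a common $e$.
Rescale the vectors of each normal basis by units and monomials, so that no
monomial of any $\mathfrak a_i$ lies in $R_e$ and
$0\le\operatorname{Re}\alpha_{ij}<1/e$. This does not change the filtration.
A block $\phi$ of a flat morphism, from type $(\mathfrak a,\alpha)$ to type
$(\mathfrak a',\alpha')$, satisfies
$$
d\phi+d(\mathfrak a'-\mathfrak a)\,\phi
+\sum_j(M'_j\phi-\phi M_j)\,dz_j/z_j=0.
$$
If $\mathfrak a'\ne\mathfrak a$, their difference has a pole along some
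$z_j=0$, and comparison of orders in $z_j$ gives $\phi=0$. Otherwise a
monomial $z^m$ can occur in $\phi$ only if $m_j=\alpha_j-\alpha'_j$ for
$j\le k$ and $m_j=0$ for $j>k$. This forces $m=0$ and $\alpha=\alpha'$.

Thus flat morphisms have constant matrices that preserve weights. The
filtration of $E\otimes K_e$ is therefore functorial and exact in $E$. In a
weighted frame one sees that the invariants of $\operatorname{Gal}(K_e/K_1)$
in its step of index $a$ are $E^a\otimes R_1$. Both assertions follow by the
faithful flatness of completion.
\end{proof}

\subsection{The semisimple case}
The next lemma belongs to the theory of Simpson and Mochizuki
\cite{Si,Mo}. We include its short proof.

\begin{lemma}\label{bochner}
Let $E$ and $E'$ be flat bundles with pluriharmonic DM metrics. Every flat
morphism $\phi:E'\to E$ commutes with $\theta$ and $\theta^\dagger$.
Moreover, $E$ is semisimple.
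\end{lemma}

\begin{proof}
Regard $\phi\ne0$ as a nowhere vanishing flat section of the pluriharmonic
bundle $\Hom(E',E)$. Restrict to a smooth connected algebraic curve in $U$,
and write the Higgs field of this bundle locally as $M\,dz$. From
$\nabla\phi=0$ and $\nabla^u\theta=0$ we get
$$
\partial_z|\phi|^2=-2\langle M\phi,\phi\rangle,\qquad
\partial_{\bar z}\partial_z|\phi|^2=2|M\phi|^2+2|M^*\phi|^2.
$$
By the Cauchy-Schwarz inequality, $\log|\phi|$ is subharmonic. Since
$|\phi|\prec1$, it extends subharmonically to the completed curve, and so it
is constant. Hence $M\phi=M^*\phi=0$. Every tangent vector is tangent to such
a curve, and the first assertion follows.

Let $S\subset E$ be a flat subbundle of rank $s$. By \ref{KM}(ii), the first
assertion applies to $\det S\to\wedge^sE$. It shows that $S$ is stable under
$\theta$ and $\theta^\dagger$, and hence under $\nabla^u$. The same then
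holds for $S^\perp$. The orthogonal projection onto $S$ is therefore
horizontal, so holomorphic. Being bounded, it is meromorphic along $D$, and
hence algebraic.
\end{proof}

For a semisimple flat bundle, let $\nabla^c=\nabla-2\theta$ be the Chern
connection of a pluriharmonic DM metric.

\begin{proposition}\label{ss}
\textup{(i)} The connection $\nabla^c$ is independent of the metric, and
morphisms of semisimple flat bundles are parallel for it. A pullback of a
semisimple flat bundle is semisimple, and $\nabla^c$ commutes with pullback.

\textup{(ii)} $\nabla^c$ is tempered relative to the DM metrics.

\textup{(iii)} For $p\ge2$, the form $N_p(\nabla,\nabla^c)$ is identically
zero.
\end{proposition}

\begin{proof}
Part (i) follows from \ref{bochner} and \ref{formal}(i).

(ii) Take the metric of \ref{KM}(ii). A form bounded for the Poincar\'e
metric has bounded coefficients in the coordinates $w$, so the curvature of
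$\nabla^c$ is bounded. Apply Lemma~\ref{grad} to a member $v_i$ of a weighted
frame, on discs of a fixed small radius in each $w_j$-direction. On such a
disc, $|z|^{a_i}$ and the logarithmic factors vary by bounded ratios. We
obtain $|\nabla^cv_i|_h\prec|z|^{a_i}$, that is, $|\nabla^c-d_v|_h\prec1$.

(iii) The curvature of $\nabla-2s\theta$ is
$-2s(\theta\theta^\dagger+\theta^\dagger\theta)$. As
$\theta^2=(\theta^\dagger)^2=0$, the transgression form is a multiple of
$$
\tr\big(\theta\,(\theta\theta^\dagger)^{p-1}\big)
+\tr\big(\theta\,(\theta^\dagger\theta)^{p-1}\big).
$$
For $p\ge2$ the first term contains $\theta^2$, and so does the second after
a cyclic permutation.
\end{proof}

\subsection{Extensions}\label{ext}

\begin{proposition}\label{all}
Every flat bundle $E$ on $U$ has a connection, tempered relative to its DM
metrics, that preserves every flat subbundle and induces $\nabla^c$ on every
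semisimple subquotient.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the category of flat subquotients of the bundles
$E^{\oplus m}$. By Tannakian duality, it is the category of finite
dimensional modules over a finite dimensional algebra, namely the span of the
differential Galois group of $E$ in the endomorphisms of a fiber. So
$\mathcal C$ has finitely many simple objects $V_i$, and these have
projective covers $\widetilde V_i\to V_i$. The space
$\Hom_{\mathcal C}(\widetilde V_i,V_j)$ is zero for $i\ne j$, and is spanned
by the projection for $i=j$.

Fix a composition series of $E$. Choose DM metrics on its terms, on the $V_i$
and on the $\widetilde V_i$. Take a compactification on which all of them are
DM and on which the connections $\nabla^c$ of the $V_i$ are tempered.

On a small chart, \ref{formal}(iii) allows us to lift a weighted frame of
$V_i$ to sections of $\widetilde V_i$ lying in the corresponding steps of the
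filtration. This gives holomorphic splittings $s_i:V_i\to\widetilde V_i$ with
$s_i(V_i^a)\subset\widetilde V_i^a$. For $M\in\mathcal C$ define, over the
part of the chart in $U$,
$$
\Psi_M:\bigoplus_iV_i\otimes\Hom_{\mathcal C}(\widetilde V_i,M)\to M,\qquad
v\otimes\phi\mapsto\phi(s_iv).
$$
This is a natural transformation between exact functors of $M$, with values
in holomorphic bundles. It is an isomorphism for simple $M$, and hence for
all $M$. The same induction along the chosen composition series, with
\ref{formal}(ii) and (iii), shows that $\Psi_E$ is an isomorphism of filtered
bundles. Thus $\Psi_E$ carries weighted frames to weighted frames.

Transport the connection $\bigoplus_i\nabla^c\otimes1$ by $\Psi_M$. The
resulting local connections are natural in $M$, equal to $\nabla^c$ on the
$V_i$, and tempered on $E$. Patch them by one partition of unity on $\Ubar$,
the same for all $M$. The three properties persist, the last by
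\ref{convex}(i). Naturality implies that every flat subbundle of $E$ is
preserved. With \ref{ss}(i), it also shows that the connection induced on a
semisimple subquotient is $\nabla^c$.
\end{proof}

\subsection{Interpolation over the simplices}

\begin{theorem}\label{flat}
Let $(E,\nabla)$ be a flat vector bundle over a smooth simplicial variety
$X\sd$. Then $\gamma_{N_p}(\nabla)=0$ for $p\ge2$. If $\nabla$ has regular
singularities, this holds for $p=1$ too.
\end{theorem}

\begin{proof}
We identify a non-empty subset $\sigma\subset\{0,\dots,n\}$ having $m+1$
elements with the corresponding face map $\sigma:X_n\to X_m$.

We first reduce to the case of affine components. By Thomason's form of
Jouanolou's device \cite[Proposition~4.4]{We}, each $X_m$ carries a vector
bundle torsor $J_m$ whose components are affine. Let $Y_n$ be the fiber
product over $X_n$ of all the $\sigma^*J_m$. The projections onto the factors
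indexed by subsets of a face make $Y\sd$ a simplicial variety over $X\sd$.
The components of $Y_n$ are affine, because $Y_n\to J_n$ is an affine
morphism, and $Y_n\to X_n$ is a bundle of affine spaces. By \ref{pull}(i) we
may replace $X\sd$ by $Y\sd$.

Give $E$ a DM metric on each component. By \ref{formal}, these metrics are
compatible with the face maps up to $\asymp$. If $\nabla$ is regular, we may
take all $\mathfrak a_i=0$. Then
$\nabla E^a\subset E^a\otimes\Omega^1(\log D)$, so $\nabla$ is itself
tempered and \ref{vanish} applies for all $p\ge1$.

Now let $\nabla$ be arbitrary and $p\ge2$. Choose a connection $\nabla'_m$
over each $X_m$ by applying \ref{all} to every component. No compatibility
between different $m$ is required. Fix a smooth function $\chi:\R\to[0,1]$
with $\chi(0)=0$ and $\chi=1$ on $[\frac12,\infty)$. On $\Delta^n$ put
$$
\lambda_j=\chi\Big(\frac{t_j}{t_0^2+\dots+t_n^2}\Big),\qquad
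\rho_\sigma=\prod_{j\in\sigma}\lambda_j\prod_{j\notin\sigma}(1-\lambda_j).
$$
Since $\sum t_i^2\le\max t_i$, we have $\lambda_j=1$ near any point at which
$t_j$ is a largest coordinate. In particular, the $\rho_\sigma$ with
$\sigma\ne\emptyset$ have sum $1$. On the face $t_j=0$, the function
$\rho_\sigma$ vanishes if $j\in\sigma$, and otherwise equals the function
defined in the same way on that face. Therefore
$$
\nabla'=\sum_\sigma\rho_\sigma\,\sigma^*\nabla'_{|\sigma|-1}
\qquad\text{on }\Delta^n\times X_n
$$
defines a connection on $E\to X\sd$. It is tempered by \ref{convex}(i), so
$\gamma_{N_p}(\nabla')=0$ by \ref{vanish}. In view of \ref{exist}(c), it
remains to show that $N_p(\nabla,\nabla')=0$.

Fix a component $U$ of $X_n$ and a point of $\Delta^n$, and let $t_j$ be a
largest coordinate of that point. On a neighborhood $O$ of the point,
$\rho_\sigma=0$ unless $j\in\sigma$. Let $U_0$ be the component of $X_0$ that
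contains the image of $U$ under the $j$th vertex map, and choose a
composition series of $E|_{U_0}$.

If $j\in\sigma$, the vertex map factors as $U\to U_\sigma\to U_0$, where
$U_\sigma$ is the component containing $\sigma(U)$. By \ref{ss}(i), the
series pulls back to a filtration of $E|_{U_\sigma}$ by flat subbundles with
semisimple quotients. So $\nabla'_{|\sigma|-1}$ preserves this filtration,
and induces on its quotients the pullbacks of the connections $\nabla^c$ from
$U_0$.

It follows that, over $O\times U$, both $\nabla$ and $\nabla'$ preserve the
pulled back filtration. On its quotients they induce the pullbacks from $U_0$
of $\nabla$ and $\nabla^c$ respectively. The trace of a product of block
triangular matrices depends only on the diagonal blocks. Hence
$N_p(\nabla,\nabla')$ is, over $O\times U$, a sum of pullbacks of forms
$N_p(\nabla,\nabla^c)$. These vanish by \ref{ss}(iii).
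\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Apply \ref{flat} to the vector bundle associated to each representation of
$G$. By \ref{traces} and \ref{exist}, $\gamma_\Phi(\nabla)=0$ for all
$\Phi\in I^p(G)$. Since $\Phi(\nabla)=0$, Proposition~\ref{measure} completes
the proof.
\end{proof}

\section{Complements}\label{compl}

\subsection{Singular varieties and quotients}
Let $X$ be any complex variety, and let $X\sd\to X$ be a proper hypercovering
by smooth varieties. Then $X\sd$ computes the singular cohomology of $X$
\cite{De}, and by definition it computes the Deligne-Beilinson cohomology. A
bundle with an integrable connection $E\to E\otimes\Omega^1_X$ pulls back to
a flat bundle on $X\sd$, and its two characteristic classes are those of the
pullback. So Theorem~\ref{thm1} holds over $X$, with no hypothesis on the
singularities of $X$.

Similarly, suppose that a discrete or algebraic group $H$ acts on a smooth
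variety $X$. Taking $X_n=H^n\times X$, we obtain Theorem~\ref{thm1} for flat
bundles on the quotient stack $[X/H]$.

\subsection{The case $p=1$}
Suppose that the components of $X\sd$ are quasi-projective, as we may after
the reduction made in the proof of \ref{flat}. The flat line bundle $\det E$
is simple on each component. By \ref{ss}, its Higgs fields are compatible
with the face maps, so they define a cocycle $\theta\in A^1(X\sd)$, and
$\nabla-2\theta$ is a tempered connection on $\det E$. Hence
$\gamma_{N_1}(\nabla)=2\theta$. The polynomial attached to $c_1$ is $-N_1$,
and \ref{measure} shows that (\ref{nat}) takes $\widehat c_1(E,\nabla)$ to
$$
c_1^B(E)-2\kappa(\theta).
$$

\begin{example}\label{ell}
The correction term can be non-zero. Let $C$ be an affine elliptic curve in
Weierstrass form, and let $\eta=x\,dx/y$. The class of $\eta$ is not in
$F^1H^1(C,\C)$. For the connection $d+\lambda\eta$ on the trivial line bundle
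we have $c_1^B=0$, while $\widehat c_1$ maps to the class of $-\lambda\eta$
in
$$
H^1(C,\C)/\big(F^1+H^1(C,\Z(1))\big)\subset\Hdel^2(C,\Z(1)).
$$
This class is non-zero for all but countably many $\lambda$.
\end{example}

\subsection{The role of flatness}
An algebraic connection whose Chern forms vanish also has classes
$\widehat c_p\in H^{2p-1}(X,\C/\Z(p))$. Theorem~\ref{thm1} does not extend to
such connections.

\begin{example}
With $C$ and $\eta$ as in \ref{ell}, let $X=C^3$ and
$\omega=\lambda\,\eta_1\wedge\eta_2\wedge\eta_3$. For $\lambda\ne0$ the class
of $\omega$ is not in $F^2H^3(X,\C)$. Since $X$ is affine, we can write
$\omega=\sum\alpha_l\wedge d\beta_l$ with algebraic $1$-forms
$\alpha_l,\beta_l$. Let $\nabla$ be the diagonal connection on a trivial
bundle whose entries are
$$
\pm(\alpha_l+\beta_l),\qquad\pm i(\alpha_l-\beta_l).
$$
Its first Chern form is zero, and the others vanish because they are
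holomorphic of degree greater than $3$. We have
$$
N_2(d,\nabla)=4\sum(\alpha_l\wedge d\beta_l+\beta_l\wedge d\alpha_l),
$$
which is cohomologous to $8\omega$. On traceless matrices the polynomial
attached to $c_2$ is $-N_2/2$, so $\widehat c_2$ is the class of $-4\omega$.
For all but countably many $\lambda$, its image in $\Hdel^4(X,\Z(2))$ differs
from $c_2^B=0$.
\end{example}

\appendix

\section{Two analytic arguments}

\subsection{Proof of Proposition~\ref{poincare}}\label{A1}
Let $\cT$ be the complex of sheaves on $\Ubar$ of smooth forms on $U$ with
$|\alpha|\prec1$ and $|d\alpha|\prec1$. Let $\cT_\infty\subset\cT$ consist of
the forms whose coefficients in the coordinates $w$ have all their
derivatives $\prec1$. By \cite{BKK} (Theorem~1.5 of the arXiv version), the
inclusion $\Omega^\bullet_\Ubar(\log D)\to\cT_\infty$ is a filtered
quasi-isomorphism for $F$. The same is classically true of its inclusion in
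the smooth logarithmic complex. The sheaves $F^p\cT$ are fine, and $F^pT(U)$
is the directed union of their global sections over all $\Ubar$. So it
suffices to show that $F^p\cT_\infty\to F^p\cT$ is a quasi-isomorphism on
stalks.

Let $\Gamma$ be the standard fundamental solution of
$\sum\partial_{w_j}\partial_{\bar w_j}$ on $\C^d$. Let $\psi$ be a cutoff
function equal to $1$ near $0$ and supported in a small ball. The functions
$k_j=\partial_{w_j}(\psi\Gamma)$ are integrable with compact support, and
$$
\sum_j\partial_{\bar w_j}k_j=\delta_0-\varphi,\qquad
\varphi\in C_c^\infty(\C^d).
$$
Regard a form on a chart as a form in $w$, periodic in
$\operatorname{Im}w_1,\dots,\operatorname{Im}w_k$. Convolving coefficients,
put
$$
R\alpha=\varphi*\alpha,\qquad
K\alpha=\sum_jk_j*(\partial_{\bar w_j}\lrcorner\,\alpha).
$$
These are defined on a smaller chart if the ball is small enough. Cartan's
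formula gives
$$
dK+Kd=1-R.
$$

Both operators preserve $F^p$, smoothness, periodicity and polynomial growth
in $\operatorname{Re}w$. The identity then shows that $K$ preserves $\cT$. It
also preserves $\cT_\infty$, and $R$ maps $\cT$ into $\cT_\infty$. A closed
germ $\alpha$ of $F^p\cT$ equals $R\alpha+dK\alpha$, which gives surjectivity
on cohomology. If a germ $\alpha$ of $F^p\cT_\infty$ equals $d\beta$ with
$\beta\in F^p\cT$, then $\alpha=d(R\beta+K\alpha)$, which gives injectivity.
\qed

\subsection{A gradient estimate}

\begin{lemma}\label{grad}
Consider a hermitian holomorphic bundle on the disc $|w|<\varepsilon$ whose
Chern connection $\nabla$ has curvature bounded by $C$. Every holomorphic
section $s$ satisfies $|\nabla s|(0)\le C'\sup|s|$, where $C'$ depends only
on $C$, $\varepsilon$ and the rank.
\end{lemma}

\begin{proof}
Assume that $|s|\le1$, and put $\tau=\nabla_ws$. Then
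$\nabla_{\bar w}\tau$ is the curvature applied to $s$, so it is bounded.
Integrating
$$
\partial_{\bar w}\partial_w|s|^2=|\tau|^2+\langle\nabla_{\bar w}\tau,s\rangle
$$
against a cutoff function bounds $\tau$ in $L^2$ on a smaller disc.

In a unitary frame obtained by parallel transport along rays, the connection
matrix is bounded in terms of $C\varepsilon$. In that frame
$|\partial_{\bar w}\tau|\le C''(1+|\tau|)$. Apply the Cauchy-Pompeiu formula
to $\tau$ times a cutoff function. As $1/w$ is locally in $L^{4/3}$, Young's
inequality bounds $\tau$ in $L^4$ on a still smaller disc. A second
application, with H\"older's inequality, bounds $\tau(0)$.
\end{proof}

\end{document}
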